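\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ttt}[theo]{}
\newtheorem{nota}[theo]{Notation}
\newtheorem{facts}[theo]{Facts}
\newtheorem{cons}[theo]{Construction}
\theoremstyle{remark}
\newtheorem{rems}[theo]{Remarks}
\numberwithin{equation}{section}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bP}{{\bf P}}
\newcommand{\calM}{\mathscr{M}}
\newcommand{\calO}{\mathscr{O}}
\newcommand{\calP}{\mathscr{P}}
\newcommand{\kb}{{\overline{k}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\proofname}{\normalfont\bfseries Proof}
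\newcommand{\step}[2]{\smallskip\noindent{\em #1 step.} #2\par\noindent}

\begin{document}

\title[$R$-equivalence on $p$-adic cubic surfaces]{$R$-equivalence and the 27 lines\\ for cubic surfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth cubic surface over a finite extension $k$ of $\bbQ_p$, for $p$ odd. We show that two $k$-rational points on $X$ are $R$-equivalent if and only if they are Brauer equivalent. Nothing is assumed about the reduction of $X$. The proof is organized by the Galois action on the 27 lines. Its main ingredient is a descent of the tangent construction along extensions of odd degree. As an application, a smooth cubic hypersurface over $k$ of any dimension $\geq 2$ has at most nine $R$-equivalence classes.
\end{abstract}

\maketitle

\section*{Introduction}

In his book on cubic forms \cite{Ma}, Yu.\,I.~Manin introduced two ways to sort the rational points of a smooth cubic surface $X$ into classes.

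The first is geometric. Two points are {\em $R$-equivalent\/} when a chain of rational curves, each parametrized over the base field, leads from one to the other. The second is cohomological. Two points are {\em Brauer equivalent\/} when every element of $\Br(X)$ takes the same value at both. The second relation is governed by the Galois action on the 27 lines and is well suited for calculations. The first is hard to decide, since no bound for the degrees of the curves is given.

$R$-equivalence implies Brauer equivalence. The question whether the converse is true over a $p$-adic field goes back to Manin's book. By a theorem of J.-L.~Colliot-Th\'el\`ene \cite{CT1}, it amounts to asking whether rationally equivalent points are $R$-equivalent. A positive answer would follow from the rationality of those universal torsors that have a rational point, as envisaged by Colliot-Th\'el\`ene and J.-J.~Sansuc \cite{CS2}. Y.~Tschinkel and Z.~Zhang \cite{TZ} recently proved this rationality for del Pezzo surfaces of degree four, and hence settled the case that $X$ contains a rational line. In degree two, rationality of the torsors may fail \cite{Ir}. In degree three, it is open.

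Over a $p$-adic field, the number of $R$-equivalence classes is finite \cite{Ma,Ko1}. The case of good reduction was studied by Sir Peter Swinnerton-Dyer \cite{SD1}, by J.~Koll\'ar \cite{Ko2}, and by D.~Kanevsky, J.~Salazar, and M.~Harvey \cite{KSH}. We are not aware of a published result for arbitrary bad reduction that goes beyond finiteness.\bigskip

\noindent
{\bf The main result.}
We answer the question for every odd prime.

\begin{theo}\label{main}
Let $p \neq 2$, let $k$ be a finite extension of\/ $\bbQ_p$, and let $X$ be a smooth cubic surface over $k$. Then, for $x,y \in X(k)$, the following are equivalent.
\begin{enumerate}
\item[\rm i)] $x$ and $y$ are $R$-equivalent.
\item[\rm ii)] $x$ and $y$ are rationally equivalent as zero-cycles.
\item[\rm iii)] $x$ and $y$ are Brauer equivalent.
\end{enumerate}
\end{theo}

\noindent
{\bf An application.}
In particular, the Galois action on the lines bounds the number of classes. This leads to a bound that is valid in all dimensions.

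\begin{theo}\label{nine}
Let $k$ be as in Theorem \ref{main}, and let $V$ be a smooth cubic hypersurface over $k$ of dimension at least two such that $V(k) \neq \emptyset$. Then the number of $R$-equivalence classes on $V(k)$ is\/ $1$, $2$, $3$, $4$, or\/ $9$. If\/ $V$ is a surface then it divides $\#H^1(k, \Pic V_\kb)$.
\end{theo}

\noindent
For comparison, D.~Madore \cite{Md} showed that there is only one class when the dimension is at least ten.\bigskip

\noindent
{\bf The method.}
We first show that rational equivalence and $R$-equivalence agree on the Hilbert scheme of four points on $X$. In order to get back from four points to one, we use the net of quadrics that V.~Alexeev and S.~Schreieder \cite{AS} introduced to prove the conjecture of Cassels and Swinnerton-Dyer. For a suitable quadruple, their construction turns out to reproduce the tangent construction. Thus, it multiplies classes by $-2$ and loses all information on $2$-torsion.

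The difficulty is to recover this information, for which we have two devices. The lines through a point $y \in X$ that are tangent to $X$ form a plane quartic. If this quartic has a divisor of odd degree then a degeneration of the net of quadrics returns $y$ itself (Theorem \ref{odd}). Further, for certain Galois actions, a quadratic twist of the blow-up of $X$ in $y$ is birationally equivalent to a form of $\bP^1 \times \bP^1$ (Proposition \ref{twist}).

Over $\bbQ$, all subgroups of $W(E_6)$ occur as Galois groups of the 27 lines, as was shown by A.-S.~Elsenhans and J.~Jahnel \cite{EJ}. Over a $p$-adic field with $p$ odd, the group always has a normal subgroup of odd order with a $2$-group as the quotient. For such groups, the two devices cover all the cases that are not elementary.\bigskip

\noindent
{\bf What remains open.}
We do not settle the case $p=2$. What we can prove there is collected in Remarks \ref{final}. Neither do we obtain the finiteness of $R$-equivalence over number fields.

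\section{$R$-equivalence and the composition law}

In this section, we set up our conventions and state the results that are taken from the literature.

\begin{nota}
Throughout, $k$ is a finite extension of $\bbQ_p$ and $\Gamma := \Gal(\kb/k)$. The prime $p$ is arbitrary until Section \ref{Galois}. By $X \subset \bP^3$, we denote a smooth cubic surface over $k$ such that $X(k) \neq \emptyset$, by $F$ its equation, by $H$ the class of a plane section, and by $h := H^2 \in \CH_0(X)$ the class of a line section. We write $\equiv$ for rational equivalence, $A_0(X) \subset \CH_0(X)$ for the subgroup of degree zero, and $[x]$ for the $R$-equivalence class of a point. The word ``close'' refers to the $p$-adic topology and the word ``general'' to the Zariski topology.
\end{nota}

\begin{facts}\label{Rfacts}
Let $V$ and $W$ be smooth, projective, and geometrically rationally connected varieties over $k$.\smallskip

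\noindent
i) The set $V(k)/R$ is finite and each class is open in $V(k)$. If $\dim V > 0$ then every point of $V(k)$ is the image of a $k$-rational point under a non-constant morphism $\bP^1_k \to V$ \cite[Theorem 1.4 and Corollary 1.5]{Ko1}. In particular, each class is Zariski dense, and so has general representatives.\smallskip

\noindent
ii) The set $V(k)/R$ is a birational invariant \cite[Proposition 10]{CS1}. Hence, a rational map from $V$ to $W$ sends $R$-equivalent points of its domain to $R$-equivalent points. It induces a map $V(k)/R \to W(k)/R$.\smallskip

\noindent
iii) Let $\calP$ be obtained from $V$ by repeatedly passing to a non-empty open subset, to a vector bundle, or to the projectivization of a vector bundle. Then $\calP$ is birationally equivalent over $V$ to some $V \times \bP^n$. Thus, for a morphism $f\colon \calP \to W$ and $z \in \calP(k)$, the class $[f(z)]$ depends only on the class of the image of $z$ in $V$.
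\end{facts}

\begin{facts}\label{Bfacts}
i) One has $\Br(X)/\Br(k) \cong H^1(k, \Pic X_\kb)$, and evaluation induces an injection
$$A_0(X) \hookrightarrow \Hom(H^1(k, \Pic X_\kb), \bbQ/\bbZ) \, .$$
This is due to Colliot-Th\'el\`ene \cite{CT1} and builds on work of S.~Bloch \cite{Bl}. In particular, assertions ii) and iii) of Theorem \ref{main} are equivalent. Clearly, i) implies ii).\smallskip

\noindent
ii) The group $H^1(k, \Pic X_\kb)$ is isomorphic to $0$, $\bbZ/2\bbZ$, $\bbZ/3\bbZ$, $(\bbZ/2\bbZ)^2$, or $(\bbZ/3\bbZ)^2$ \cite{SD2}.
\end{facts}

\begin{ttt}[The composition law \cite{Ma}]
Sending two points to the third point of intersection of their line with $X$ is a rational map from $X \times X$ to $X$. It induces a commutative operation $\circ$ on $X(k)/R$ such that $a \circ (a \circ b) = b$. In particular, $a \circ b = a \circ b'$ implies $b = b'$.

If a line cuts out the cycle $x+y+z$ on $X$, for $x,y,z \in X(k)$, then $[z] = [x] \circ [y]$. As the classes are open, this includes tangent lines. We call a class of the form $a \circ a$ a {\em double}.
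\end{ttt}

\begin{lem}\label{double}
Every double $d$ satisfies $d \circ d = d$ and\/ $3d \equiv h$. Every class $a$ satisfies $6a \equiv 2h$.
\end{lem}

\begin{proof}
Let $d = a \circ a$, and let $x \in a$ lie on none of the 27 lines. The tangent plane at $x$ meets $X$ in a geometrically integral cubic curve with a double point at $x$. This curve is rational and all its smooth $k$-rational points belong to $d$. A general secant meets it in three such points, which shows the first assertion. The second follows, as $d \equiv h - 2a$.
\end{proof}

\begin{ttt}[The lattice \cite{Ma,Do}]\label{lattice}
The orthogonal complement $\Lambda \subset \Pic X_\kb$ of $H$ is a negative definite root lattice of type $E_6$. We put
$$M := \Lambda/2\Lambda \, .$$
As $H^2 = 3$, there is the decomposition $\Pic X_\kb/2\Pic X_\kb = M \oplus \bbF_2 H$ of $\Gamma$-modules.

The quadratic form $\lambda \mapsto \lambda^2/2 \bmod 2$ on $M$ is non-degenerate. Its 27 non-zero isotropic vectors are the classes of $3\ell - H$, for $\ell$ the 27 lines. Its 36 anisotropic vectors are the classes of the 36 pairs $\pm\beta$ of roots. For each root $\beta$, the linear system $|H+\beta|$ contracts six skew lines and maps $X_\kb$ onto $\bP^2$.
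\end{ttt}

\section{The Hilbert scheme of four points}

\begin{nota}
The Hilbert scheme $X^{[n]}$ of $n$ points on $X$ is smooth and projective \cite{Fo}, and geometrically rationally connected. Disjoint union defines rational maps from $X^{[m]} \times X^{[n]}$ to $X^{[m+n]}$. They make the union $\calM$ of the sets
$$\calM_n := X^{[n]}(k)/R \, , \quad n \geq 0 \, ,$$
into a commutative monoid. We identify reduced finite subschemes with their zero-cycles.
\end{nota}

\begin{lem}\label{stable}
Let $Z, Z' \subset X$ be reduced finite subschemes such that $Z \equiv Z'$. Then there is some $w \in \calM$ such that\/ $[Z] + w = [Z'] + w$.
\end{lem}

\begin{proof}
{\em First step.} Norms.

\noindent
Let $k'/k$ be an extension of degree $n$. Sending a point to the set of its conjugates is a rational map from $\Res_{k'/k} X$ to $X^{[n]}$. It induces a map $N_{k'}\colon X(k')/R \to \calM_n$. For a closed point $x$ with residue field $k'$, one has $N_{k'}(x) = [x]$. We claim that
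\begin{equation}\label{norm}
N_{k''}(x) = [k'':k'] \cdot N_{k'}(x)
\end{equation}
for every $x \in X(k')$ and every finite extension $k''/k'$.

Put $m := [k'':k']$. By \ref{Rfacts}.i), there is a morphism $\varphi\colon \bP^1_{k'} \to X_{k'}$ that is birational onto its image and maps $\bP^1(k')$ into the class of $x$. The effective divisors of degree $m$ on $\bP^1_{k'}$ are parametrized by the rational variety $\Res_{k'/k} \bP^m$, and $\varphi$ induces a rational map from this variety to $X^{[mn]}$. The divisor given by a general point of $\bP^1(k'')$ is mapped into the left hand side of (\ref{norm}). The sum of $m$ general points of $\bP^1(k')$ is mapped into the right hand side. This proves the claim.

\step{Second}{A reduced subscheme $Y$ that is sufficiently close, as a cycle, to an effective cycle $\sum m_i x_i$ satisfies $[Y] = \sum m_i [x_i]$.}
The geometric points of $Y$ fall into clusters, with $m_i$ points around each geometric point $x$ of $x_i$. An element of $\Gamma$ that fixes a point $z$ of this cluster fixes $x$, too. I.e., $k(z) \supseteq k(x)$. As $k$ has only finitely many extensions of bounded degree, we may assume that $z$ and $x$ are $R$-equivalent over $k(z)$. By (\ref{norm}), the closed point underlying $z$ then has the class $[k(z):k(x)] \cdot [x_i]$. Summing up gives the assertion.

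\step{Third}{Conclusion.}
The rule $x \mapsto [x]$ on closed points defines a homomorphism $\psi$ from the group of zero-cycles to the Grothendieck group of $\calM$. We have to show that it factors via $\CH_0(X)$. Let $\nu\colon C \to X$ be the normalization of an integral curve on $X$, and let $f\colon C \to \bP^1_k$ be finite. For all but finitely many $t \in k$, the cycle $\nu_* f^*(t)$ is reduced. These cycles form a rational curve in a Hilbert scheme and therefore all have the same class. Letting $t$ tend to $0$ and to $\infty$, the second step yields $\psi(\nu_* f^*(0)) = \psi(\nu_* f^*(\infty))$.
\end{proof}

\begin{ttt}
In order to remove $w$, we apply the theorem of Riemann--Roch to curves on $X$. This technique goes back to D.~Coray \cite{Co} and was developed further in \cite{CT2}, where it serves to make zero-cycles effective.
\end{ttt}

\begin{lem}[Cancellation]\label{cancel}
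Let $L$ be a very ample divisor on $X$ or on the blow-up of $X$ in a $k$-rational point. Denote by $g$ the genus of the smooth curves in $|L|$, and suppose that
$$g \leq n \quad\text{and}\quad n + 2e \leq \dim |L| \, .$$
Then, for $a,a' \in \calM_n$ and $w \in \calM_e$, the equation $a + w = a' + w$ implies $a = a'$.
\end{lem}

\begin{proof}
All finite subschemes below are understood to be reduced and to avoid the centre of the blow-up. Let $\calP$ be the variety of all quadruples $(A,W,C,Z)$ of the following kind. $A \in X^{[n+e]}$ and $W \in X^{[e]}$ are disjoint, and $A+W$ imposes independent conditions on $|L|$. The curve $C \in |L|$ is smooth and contains $A+W$. The divisor $A-W$ is non-special on $C$, and $Z \in |A-W|$.

We will see in a moment that $\calP \neq \emptyset$. It is obtained from $X^{[n+e]} \times X^{[e]}$ as in \ref{Rfacts}.iii). Thus, there is a map $s\colon \calM_{n+e} \times \calM_e \to \calM_n$ such that $[Z] = s([A],[W])$ on $\calP(k)$. It suffices to show that $s(a+w,w) = a$.

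The triples $(C,Z,W)$, consisting of a smooth curve $C \in |L|$ and disjoint divisors of degrees $n$ and $e$ on $C$, form a geometrically irreducible variety. On a dense open subset, $Z$ is non-special and $Z+W$ imposes independent conditions on $|L|$. Indeed, $n \geq g$, and any number $\leq \dim|L|$ of general points on $C$ impose independent conditions. This subset is open in a projective bundle over an open part of $X^{[n]} \times X^{[e]}$. Hence, it has a $k$-rational point such that $Z \in a$ and $W \in w$.

Choose a general $k$-rational divisor $W'$ on $C$ close to $W$. As $n+2e \leq \dim|L|$, the scheme $Z+W+W'$ still imposes independent conditions. The Abel--Jacobi map of $C$ is smooth at $Z$. Consequently, $Z+W-W'$ is non-special and linearly equivalent to an effective divisor $Z'$ close to $Z$. Thus, $(Z+W,W',C,Z') \in \calP(k)$ and $s(a+w,w) = [Z'] = a$.
\end{proof}

\begin{prop}\label{hilb}
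{\rm i)} Two reduced subschemes of $X$ of degree four that are rationally equivalent are $R$-equivalent on $X^{[4]}$.

\noindent
{\rm ii)} If $X$ contains a line defined over $k$ then the same is true in degree two.
\end{prop}

\begin{proof}
i) Put $g_m := \frac32 m(m-1) + 1$. The system $|mH|$ has genus $g_m$ and dimension $g_{m+1}-1$. Thus, Lemma \ref{cancel} applies for $e=1$ and $g_m \leq n \leq g_{m+1}-3$.

For the remaining values of $n$, blow up a $k$-rational point outside the 27 lines. The result is a del Pezzo surface of degree two, with exceptional curve $E$. For $m \geq 3$, the divisor $mH-3E = 3(H-E) + (m-3)H$ is very ample. Its linear system has genus $g_m-3$ and dimension at least $g_{m+1}-7 \geq g_m+2$. This covers $n = g_m-2$ and $n = g_m-1$. As $g_2=4$, cancellation holds for $e=1$ and all $n \geq 4$.

By Lemma \ref{stable}, we have $[Z]+w = [Z']+w$ for some $w \in \calM_e$. Choose $m \geq 2$ such that $3m-1 \geq 2e$, and add $g_m-4$ classes of rational points to both sides. Then $w$ may be cancelled using $L = mH$. Finally, cancel the added points, one at a time.\smallskip

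\noindent
ii) For $\ell$ the line, $|H-\ell|$ is a pencil of conics without base points. Hence, $2H-\ell$ is very ample. Its linear system has genus $2$ and dimension $6$. Therefore, cancellation for $e=1$ holds for $n=2$ and $n=3$, as well.
\end{proof}

\begin{coro}[{\rm cf.\ \cite{TZ}}]\label{line}
If $X$ contains a line defined over $k$ then rationally equivalent points on $X$ are $R$-equivalent.
\end{coro}

\begin{proof}
Let $x \equiv y$, and let $z \in X(k)$ be general. Then $x+z$ and $y+z$ are $R$-equivalent on $X^{[2]}$. The third point of intersection defines a rational map from $X^{[2]}$ to $X$. Hence, $[x] \circ [z] = [y] \circ [z]$.
\end{proof}

\section{From four points to one. Nets of quadrics.}

\begin{cons}[{Alexeev and Schreieder \cite[Section 4]{AS}}]\label{net}
Let $P = P_1+\ldots+P_4$ be a reduced subscheme of $X$ that spans $\bP^3$. Over $\kb$, choose a basis $e_1, \ldots, e_4$ representing the four points, with dual coordinates $x_1, \ldots, x_4$. For $i \neq j$, denote by $a_{ij}$ the coefficient of $x_i^2x_j$ in $F$. The tangent plane at $P_i$ is then given by $\sum_{j \neq i} a_{ij}x_j = 0$.

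Consider a bivector $v = \sum_{i<j} v_{ij}\, e_i \wedge e_j$, and put $v_{ji} := -v_{ij}$. Its contraction with $x_i$ is the vector $\sum_{j \neq i} v_{ij}e_j$. We require this vector to be tangent to $X$ at $P_i$. I.e.,
\begin{equation}\label{tang}
\sum_{j \neq i} a_{ij}v_{ij} = 0 \quad \text{for } i = 1, \ldots, 4 \, .
\end{equation}
This condition on $v$ depends neither on the scaling nor on the order of the $e_i$. Thus, its solutions form a vector bundle of rank two, defined over $k$, on the open subset of $X^{[4]}$ where (\ref{tang}) has rank four.

Suppose that the four vectors are non-zero. They define a subscheme $Z \subset X$ of length eight. A quadric $\sum_{i<j} q_{ij}x_ix_j$ contains $Z$ if and only if $\sum_{j \neq i} q_{ij}v_{ij} = 0$ for every $i$, where $q_{ji} := q_{ij}$. These four conditions sum up to zero. Hence, $Z$ lies on at least three linearly independent quadrics.

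Suppose further that three such quadrics $q,q',q''$ have only finitely many common zeroes. By B\'ezout's theorem, $Z$ is their complete intersection, so they generate its homogeneous ideal. There are unique linear forms such that
$$F = lq + l'q' + l''q'' \, .$$
If $l,l',l''$ are linearly independent then their common zero is a point $c(P,v) \in X$.

The assumptions made define an open subset of the vector bundle, on which $c$ is a $k$-morphism. The next proof shows that this subset is not empty. By \ref{Rfacts}.iii), we obtain a map
$$c\colon \calM_4 \longrightarrow X(k)/R \, .$$
\end{cons}

\begin{prop}\label{split}
For $a_1, \ldots, a_4 \in X(k)/R$ and $b := a_3 \circ a_4$, one has
$$c(a_1+a_2+a_3+a_4) = \big((a_1 \circ a_1) \circ b\big) \circ \big((a_2 \circ a_2) \circ b\big) \, .$$
\end{prop}

\begin{proof}
Let $P_i \in a_i$ be general. We use a solution of (\ref{tang}) such that $v_{12}=0$.

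\step{First}{The bivector.}
All the $a_{ij}$ are non-zero. For $i=1,2$, put $\rho_i := a_{3i}a_{i4}/(a_{4i}a_{i3})$. As a function of $P_i$, this is non-constant, since it vanishes along the tangent section at $P_3$. Thus, $\rho_1$, $\rho_2$, and $a_{34}/a_{43}$ are mutually distinct.

The first two equations of (\ref{tang}) say that $(v_{i3},v_{i4}) = s_i(a_{i4},-a_{i3})$, for $i=1,2$. Writing $r_i := a_{4i}a_{i3}s_i$, the other two become
$$a_{34}v_{34} = \rho_1r_1 + \rho_2r_2 \quad\text{and}\quad a_{43}v_{34} = r_1+r_2 \, .$$
Up to scaling, there is a unique non-zero solution, and it satisfies $r_1r_2v_{34} \neq 0$. In particular, (\ref{tang}) has rank four.

\step{Second}{The net.}
The scheme $Z$ lies on the three quadrics
$$x_1x_2 \quad\text{and}\quad x_i\tau_i + \kappa_i x_3x_4 \quad (i=1,2) \, ,$$
for $\tau_i := a_{i3}x_3 + a_{i4}x_4$ and $\kappa_i := a_{i3}v_{i3}/v_{34} \neq 0$. Their only common zeroes are $P_1, \ldots, P_4$. Therefore,
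$$F = l_0x_1x_2 + l_1x_1\tau_1 + l_2x_2\tau_2 + m\,x_3x_4 \, , \qquad m := \kappa_1l_1 + \kappa_2l_2 \, ,$$
where $l_0,l_1,l_2$ are the linear forms of Construction \ref{net}.

\step{Third}{The point.}
The plane $x_2=0$ meets $X$ in the smooth cubic $l_1x_1\tau_1 + m\,x_3x_4 = 0$. In this plane, let $Q$, $T_1$, and $R_1$ be the points where the line $m=0$ meets the lines $x_1=0$, $\tau_1=0$, and $l_1=0$, respectively. They are well-defined, as the cubic is irreducible. The lines $x_1=0$, $\tau_1=0$, and $m=0$ cut out the cycles
$$P_3+P_4+Q \, , \quad 2P_1+T_1 \, , \quad\text{and}\quad Q+T_1+R_1 \, .$$
Hence, $[R_1] = (a_1 \circ a_1) \circ b$. In the same way, one finds a point $R_2$ in the plane $x_1=0$ such that $[R_2] = (a_2 \circ a_2) \circ b$.

Both points lie on the line $l_1=l_2=0$. This line is not contained in $X$, since $R_1$ is a general point of a general plane section. The restriction of $F$ to it is $l_0x_1x_2$. Consequently, $l_0,l_1,l_2$ are linearly independent, and the line cuts out $c(P,v) + R_2 + R_1$.
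\end{proof}

\begin{coro}\label{cdouble}
{\rm i)} For every class $a$ and every double $d$, one has $c(a+3d) = a \circ a$.

\noindent
{\rm ii)} If $x,y \in X(k)$ are rationally equivalent then $[x] \circ [x] = [y] \circ [y]$.
\end{coro}

\begin{proof}
i) As $d \circ d = d$, Proposition \ref{split} gives $c(a+3d) = ((a \circ a) \circ d) \circ d = a \circ a$.

\noindent
ii) By Proposition \ref{hilb}.i), we have $[x]+3d = [y]+3d$ in $\calM_4$. Now apply i).
\end{proof}

\section{The branch quartic. Descent in odd degree.}

\begin{ttt}[{cf.\ \cite[Chapters 6 and 8]{Do}}]\label{quartic}
Let $y \in X(k)$ lie on none of the 27 lines, and let $S_y$ be the blow-up of $X$ in $y$. This is a del Pezzo surface of degree two. The projection from $y$ makes it a double cover of $\bP^2$. The covering involution $\iota$ acts as $-1$ on the orthogonal complement of the canonical class, and in particular on $\Lambda$.

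The ramification curve $\Delta_y \subset S_y$ is isomorphic to a smooth plane quartic. Its image in $X$ is cut out by the polar quadric of $y$. It is an integral curve of degree six, smooth away from $y$, and consists of the points whose tangent plane contains $y$. The exceptional curve meets $\Delta_y$ in a $k$-rational divisor of degree two.
\end{ttt}

\begin{lem}\label{index}
If $H^1(k,M)=0$ then $\Pic^1_{\Delta_y/k}$ has a $k$-rational point.
\end{lem}

\begin{proof}
Let $J$ be the Jacobian of $\Delta_y$. As $\iota$ fixes $\Delta_y$ pointwise, restriction induces a homomorphism $M \to J[2]$ of $\Gamma$-modules. Every non-zero element of $M$ is represented by the difference of two of the 27 lines. These lie over distinct bitangents, so they cut out distinct effective divisors of degree two on the non-hyperelliptic curve $\Delta_y$. Hence, the homomorphism is injective. Both groups being of order $64$, it is an isomorphism.

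The square roots of a $k$-rational divisor class of degree two form a torsor under $J[2]$. By assumption, this torsor is trivial.
\end{proof}

\begin{theo}\label{odd}
Suppose that $\Pic^1_{\Delta_y/k}$ has a $k$-rational point. Then there is a reduced subscheme $D \subset X \setminus \{y\}$ of degree three such that
$$2D+3y \equiv 3h \quad\text{and}\quad c([D+y]) = [y] \, .$$
\end{theo}

\begin{proof}
In this proof, $(i,j,m)$ always denotes a cyclic permutation of $(1,2,3)$.

\step{First}{The choice of $D$.}
The variety $\Pic^3_{\Delta_y/k}$ is smooth and has a $k$-rational point, hence a Zariski dense set of them. It is birationally equivalent to the third symmetric power of $\Delta_y$. Thus, we may choose a general $k$-rational divisor $D = P_1+P_2+P_3$ on $\Delta_y$, and consider it as a subscheme of $X$. The line through $P_i$ and $y$ cuts out $2P_i+y$. This shows that $2D+3y \equiv 3h$.

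Put $P_4 := y$. As $D$ is general, $P_1, \ldots, P_4$ span $\bP^3$ and, in the notation of \ref{net},
$$a_{i4} = 0 \quad\text{and}\quad a_{4i} \neq 0 \, .$$
We may assume, in addition, that
$$\delta := a_{12}a_{23}a_{31} - a_{21}a_{32}a_{13} \neq 0 \, .$$
Indeed, $\delta=0$ means that there is a conic in the plane of $D$ that is tangent to $X$ at all three points. A general plane meets $X$ in a smooth cubic $C$ and the image of $\Delta_y$ in six distinct points, no three of which are collinear. If $\delta$ vanished identically then, for any three of these points, twice their sum would be linearly equivalent to $2H$ on $C$. The six points would then differ by $2$-torsion elements, of which there are only four.

\step{Second}{A deformation.}
Write $v_m := v_{ij}$. The system (\ref{tang}) reads
\begin{equation}\label{sys}
a_{ij}v_m - a_{im}v_j + a_{i4}v_{i4} = 0 \quad (i=1,2,3) \, , \qquad \sum_{i=1}^3 a_{4i}v_{i4} = 0 \, .
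\end{equation}
The determinant of the first three equations with respect to $v_1,v_2,v_3$ is $\delta$. Hence, at $D+y$, the system has rank four and all solutions satisfy $v_1=v_2=v_3=0$. Fix a general $k$-rational solution. As the $a_{4i}$ are non-zero, so are its coordinates $v_{i4}$.

At this solution, $c$ is undefined. We therefore move $D$ along a $k$-analytic arc $D(\varepsilon)$ in $X^{[3]}$, keeping $y$ fixed, and extend the solution to a $k$-analytic section $v(\varepsilon)$. Over a splitting field of $D$, the basis vectors $e_i$ may be chosen analytically in $\varepsilon$. We scale them such that $v_{i4}(\varepsilon)=1$. Then
$$a_{i4} = \alpha_i\varepsilon + O(\varepsilon^2) \quad\text{and}\quad v_i = u_i\varepsilon + O(\varepsilon^2) \, ,$$
and, by (\ref{sys}), $(u_1,u_2,u_3)$ is obtained from $(\alpha_1,\alpha_2,\alpha_3)$ by a fixed invertible linear map.

The coefficient $a_{i4}$ is the value at $e_i$ of the polar form of $y$. This form cuts out a curve on $X$ that is smooth at $P_i$. Hence, the linear map sending the tangent vector of the arc to $(\alpha_1,\alpha_2,\alpha_3)$ is surjective over $\kb$. We choose a general $k$-rational tangent vector. Then each $v_i$ has a simple zero at $\varepsilon=0$, and
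$$\sigma := v_1v_2 + v_2v_3 + v_3v_1$$
has a zero of order exactly two.

\step{Third}{The net.}
Let $\varepsilon \neq 0$ be small. The scheme $Z$ of \ref{net} lies on the three quadrics
$$q_m := x_ix_j - v_mx_4(x_i-x_j) \, , \quad m = 1,2,3 \, .$$
Their common zeroes in the plane $x_4=0$ are the points of $D(\varepsilon)$. Consider a common zero such that $x_4=1$. If one of $x_1,x_2,x_3$ vanishes then all three do. Otherwise, $1/v_m = 1/x_j - 1/x_i$. Summing up yields $\sigma=0$, a contradiction. Thus, the common zeroes are finite in number, and
$$F = l_1q_1 + l_2q_2 + l_3q_3 \, .$$

\step{Fourth}{The limit.}
The coefficients of $x_i^2x_j$ and $x_ix_j^2$ show that
$$l_m = a_{ij}x_i + a_{ji}x_j + B_mx_m + A_mx_4 \, ,$$
for certain $A_m$ and $B_m$. All coefficients of $F$ are bounded for $\varepsilon \to 0$. Comparing those of $x_1x_2x_3$, $x_ix_jx_4$, and $x_ix_4^2$, we find
\begin{align*}
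B_1+B_2+B_3 &= O(1) \, , \\
A_m - v_iB_i + v_jB_j &= O(1) \, , \\
v_jA_j - v_mA_m &= a_{4i} \, .
\end{align*}
Substitute the second formula into the third, and then use the first. This gives
\begin{align*}
a_{4i} &= v_j(v_mB_m - v_iB_i) - v_m(v_iB_i - v_jB_j) + O(\varepsilon) \\
&= v_jv_m(B_j+B_m) - (v_iv_j + v_iv_m)B_i + O(\varepsilon) \\
&= -\sigma B_i + O(\varepsilon) \, .
\end{align*}
The second formula now implies that $\sigma A_m = O(\varepsilon)$. Altogether,
$$\sigma l_m = -a_{4m}x_m + O(\varepsilon) \, .$$
Since $a_{4m}$ does not vanish at $\varepsilon=0$, the forms $l_1,l_2,l_3$ are linearly independent for small $\varepsilon \neq 0$, and their common zero $c(D(\varepsilon)+y, v(\varepsilon)) \in X(k)$ converges to $y$. On the other hand, $D(\varepsilon)+y$ converges to $D+y$. As $R$-equivalence classes are open, the assertion follows.
\end{proof}

\begin{coro}\label{acyclic}
Suppose that $H^0(k,M) = H^1(k,M) = 0$. Then rationally equivalent points on $X$ are $R$-equivalent.
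\end{coro}

\begin{proof}
The $2$-torsion subgroup of $H^1(k, \Pic X_\kb)$ is the cokernel of
$$(\Pic X_\kb)^\Gamma \longrightarrow (\Pic X_\kb/2\Pic X_\kb)^\Gamma = \bbF_2H$$
and therefore zero. By \ref{Bfacts}.i), $A_0(X)$ has no $2$-torsion.

Let $d$ be a double and $y \in X(k)$ a point outside the 27 lines. Lemma \ref{double} shows that $3y \equiv h \equiv 3d$. By Lemma \ref{index}, there is a subscheme $D$ as in Theorem \ref{odd}. It satisfies $2D \equiv 3h-3y \equiv 6d$, hence $D \equiv 3d$. Proposition \ref{hilb}.i) and Corollary \ref{cdouble}.i) yield
$$[y] = c([D+y]) = c([y]+3d) = [y] \circ [y] \, .$$
As every class has a representative outside the lines, $a = a \circ a$ for all $a \in X(k)/R$. The assertion follows from Corollary \ref{cdouble}.ii).
\end{proof}

\section{Twisting the blow-up}

\begin{prop}\label{twist}
Suppose there are roots $\beta,\beta' \in \Lambda$ with $\beta \cdot \beta' = -1$ and a character $\chi\colon \Gamma \to \{\pm1\}$ such that
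$$\gamma\{\beta,\beta'\} = \{\chi(\gamma)\beta, \chi(\gamma)\beta'\} \quad \text{for every } \gamma \in \Gamma \, .$$
Then rationally equivalent points on $X$ are $R$-equivalent.
\end{prop}

\begin{proof}
Let $K$ be the fixed field of $\ker\chi$.

\step{First}{Norms from $K$.}
We have $(H+\beta) \cdot (H+\beta') = 2$. The two corresponding maps to $\bP^2$ therefore differ by a quadratic transformation, and exactly three lines are contracted by both. This triple of skew lines is defined over $K$. Contracting it gives a del Pezzo surface of degree six having a $K$-rational point. Such a surface is rational \cite[Theorem 29.4]{Ma}. Hence, $X_K$ is rational, and we may assume that $[K:k]=2$.

For $z \in X(K)$ general, let $N(z) \in X(k)$ be the third point on the line through $z$ and its conjugate. Since $\Res_{K/k} X$ is rational, all the points $N(z)$ lie in one and the same class $d$. Letting $z$ tend to a point of an arbitrary class $a$, we see that
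$$a \circ a = d \quad \text{for every } a \in X(k)/R \, .$$

\step{Second}{The twist.}
For $y \in X(k)$ outside the 27 lines, let $S_y^\chi$ be the twist of $S_y$ by $\chi$ and the involution $\iota$ of \ref{quartic}. On a dense open subset, its $k$-rational points are the points $z \in X(K)$ such that $N(z)=y$.

In the Picard group of the twist, $\gamma$ acts on $\Lambda$ as $\chi(\gamma)\gamma$. It thus stabilizes the set $\{\beta,\beta'\}$. Let $k_1$ be the quadratic \'etale $k$-algebra corresponding to this $\Gamma$-set.

For $E$ the exceptional curve, the classes $H+\beta-E$ and $H+\beta'-E$ define two pencils without base points. They consist of the curves in $|H+\beta|$ and $|H+\beta'|$ that pass through $y$. Their intersection number is $1$. Hence, together, they define a birational morphism to $\bP^1 \times \bP^1$ over $\kb$. It descends to a birational morphism
$$S_y^\chi \longrightarrow \Res_{k_1/k} C_y \, ,$$
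where $C_y$ is the conic over $k_1$ that parametrizes the first pencil.

\step{Third}{The conics $C_y$ are fibres of a smooth conic bundle over the whole of $X_{k_1}$.}
On $X_\kb$, let $U_\pm$ be the kernel of the evaluation map
$$H^0(\calO(H \pm \beta)) \otimes \calO \longrightarrow \calO(H \pm \beta) \, .$$
These are vector bundles of rank two such that $\det U_+ \otimes \det U_- \cong \calO(-2H)$. Over $k_1$, the Galois group sends $\beta$ to $\chi(\gamma)\beta$. It therefore permutes the projective bundles $\bP(U_+)$ and $\bP(U_-)$ according to $\chi$. Outside the 27 lines, $\iota$ identifies their fibres, and this is the descent datum that defines $C_y$. It suffices to show that the identification extends to an isomorphism over all of $X_\kb$.

Let $y \in X(\kb)$ be arbitrary and $s_\pm \in (U_\pm)_y$. The product $s_+s_-$ is a quadratic form that vanishes on $X$ to order two at $y$. Its differential at $y$ therefore lies in the conormal line of $X \subset \bP^3$. This defines a pairing
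$$U_+ \otimes U_- \longrightarrow \calO(-3H) \otimes \calO(2H) = \calO(-H) \, .$$
It vanishes on $s_+ \otimes s_-$ exactly when the quadric is a cone with vertex $y$. For $y$ outside the lines, this means that the two curves are interchanged by $\iota$. Thus, the pairing is non-degenerate at such $y$ and induces the identification in question. But its determinant is a section of the trivial line bundle. Consequently, it is non-degenerate everywhere.

\step{Fourth}{Conclusion.}
By the third step, the class of $C_y$ in $\Br(k_1)$ is the value at $y$ of an element of $\Br(X_{k_1})$. It therefore depends only on the class of $y$ in $\CH_0(X)$. For $y=N(z)$, the surface $S_y^\chi$ has a $k$-rational point and so $C_y$ splits.

Now let $y$ be any point outside the lines such that $y \equiv d$. Then $C_y$ splits, too, and $S_y^\chi$ is rational. Hence, $y=N(z)$ for some $z$, which shows that $y \in d$. In other words, $d$ is the only class that is rationally equivalent to $d$.

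Finally, let $a \equiv b$ be two classes. Then $a \circ b \equiv a \circ a = d$. Therefore, $a \circ b = a \circ a$ and $b=a$.
\end{proof}

\section{The Galois action on the 27 lines}\label{Galois}

\noindent
{\it The proof of the main result.}

\begin{lem}\label{normal}
If $p \neq 2$ then\/ $\Gamma$ has a closed normal subgroup $O$ of odd order such that\/ $\Gamma/O$ is a pro-$2$ group.
\end{lem}

\begin{proof}
The wild inertia group is a pro-$p$ group, and the tame inertia group is isomorphic to $\prod_{l \neq p} \bbZ_l$. Hence, $\Gamma$ has a normal subgroup of odd order with quotient $\bbZ_2 \rtimes \widehat\bbZ$. As $\bbZ_2^*$ is a pro-$2$ group, the odd part of $\widehat\bbZ$ acts trivially on $\bbZ_2$ and splits off as a direct factor. Take its preimage for $O$.
\end{proof}

\begin{ttt}
{\bf Proof of Theorem \ref{main}.}
By \ref{Bfacts}.i), we only have to show that ii) implies i). Let $O$ be as in Lemma \ref{normal}. As $O$ is of odd order, $M^O$ is an orthogonal direct summand of $M$. It is therefore a non-degenerate quadratic space over $\bbF_2$, of even dimension, on which the pro-$2$ group $\Gamma/O$ acts. We use the dictionary \ref{lattice}.\smallskip

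\noindent
{\em First case.} $\dim M^O = 4$ or $6$.

\noindent
Then $M^O$ contains $5$, $9$, or $27$ non-zero isotropic vectors. As these numbers are odd, $\Gamma/O$ fixes one of them. Thus, $X$ contains a line defined over $k$, and Corollary \ref{line} applies.\smallskip

\noindent
{\em Second case.} $M^O$ is a hyperbolic plane.

\noindent
Its two non-zero isotropic vectors correspond to a Galois invariant pair of lines $\ell,\ell'$. The product $(3\ell-H) \cdot (3\ell'-H) = 9\,\ell \cdot \ell' - 3$ is odd. Hence, the two lines are skew and $X$ is rational over $k$. There is only one $R$-equivalence class.\smallskip

\noindent
{\em Third case.} $M^O$ is an anisotropic plane.

\noindent
Its three non-zero vectors correspond to three pairs of roots, with odd intersection numbers among each other. The group $\Gamma/O$ fixes one of the vectors. Let $\pm\beta$ and $\pm\beta'$ correspond to the other two, the signs being chosen such that $\beta \cdot \beta' = -1$. Among these four roots, the only pairs with intersection number $-1$ are $\{\beta,\beta'\}$ and $\{-\beta,-\beta'\}$. They are permuted by $\Gamma$. Thus, Proposition \ref{twist} applies.\smallskip

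\noindent
{\em Fourth case.} $M^O=0$.

\noindent
Then $H^n(k,M) = H^n(\Gamma/O, M^O) = 0$ for every $n$, and Corollary \ref{acyclic} applies.
\qed
\end{ttt}\medskip

\noindent
{\it The application to cubic hypersurfaces.}

\begin{ttt}
{\bf Proof of Theorem \ref{nine}.}
The operation $\circ$ is defined on the finite set $V(k)/R$ in the same way as for surfaces. Fix a class $o$ and put $a \oplus b := o \circ (a \circ b)$.

Suppose first that $V$ is a surface. Then $a \oplus b \equiv a+b-o$. By Theorem \ref{main}, the map $a \mapsto a-o$ identifies $(V(k)/R, \oplus)$ with a subgroup of $A_0(V)$. The assertions follow from Facts \ref{Bfacts}.

In the general case, let $a,a',a''$ be any three classes. General representatives of $o,a,a',a''$ span a general $\bP^3$, which meets $V$ in a smooth cubic surface $X$. The map $X(k)/R \to V(k)/R$ respects $\circ$, and its image contains the four classes. Consequently, $(V(k)/R, \oplus)$ is a finite abelian group, and every subgroup generated by three elements is a subquotient of $(\bbZ/2\bbZ)^2$ or of $(\bbZ/3\bbZ)^2$. The group is therefore elementary abelian of rank at most two, for the prime $2$ or the prime $3$.
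\qed
\end{ttt}

\begin{rems}\label{final}
i) The bound nine is sharp. On the surface $x_1^3+x_2^3+x_3^3+7x_4^3=0$ over $\bbQ_7$, every point reduces to one of the nine $\bbF_7$-rational points of the Fermat cubic curve. The cyclic algebras of \cite[\S45]{Ma} separate these nine points.\smallskip

\noindent
ii) The assumption $p \neq 2$ was used only through Lemma \ref{normal}. For $p=2$, the conclusion of Theorem \ref{main} holds in the situations of Corollary \ref{line} and Proposition \ref{twist}. For an arbitrary surface over a $2$-adic field, we only have Corollary \ref{cdouble}.ii). In particular, $H^0(k,M)=0$ no longer implies that $H^1(k,M)=0$, so that Lemma \ref{index} does not provide the divisor of odd degree needed for Theorem \ref{odd}.
\end{rems}

\end{document}
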